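\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[american]{babel}
\usepackage{enumitem}
\usepackage{amsfonts,amssymb,amsmath,amsthm,mathrsfs}
\usepackage[left=2cm,right=2cm,top=2cm,bottom=2cm]{geometry}
\usepackage{hyperref}
\newcommand{\ii}{{\rm i}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\m}{\mathbf{m}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\tg}{\mathbf{t}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title{Large vortices in quasi-geostrophic shallow-water equations\\ move by the modified Korteweg--de Vries flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
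\begin{document}
\maketitle

\begin{abstract}
We prove that a quasi-geostrophic shallow-water vortex which is large compared with the Rossby radius $1/\lambda$ moves, on the time scale $\lambda^{3}$, by the integrable curve flow associated with the modified Korteweg--de Vries equation. This justifies the thin-jet law derived formally in the oceanographic literature around 1990. The result holds for any smooth initial shape, of any topology, up to the first contact in the limit flow. It covers patches and all monotone jet profiles of finite width, and it is stable under rough perturbations of small energy. For smooth patches the boundary converges in every $C^k$ norm at the rate $\lambda^{-2}$, so that no filament forms. We also show that, for every symmetry $\m\geqslant2$, the V-states bifurcating from the disc and from any annulus follow the buckled elastic rings for large $\lambda$, and come arbitrarily close to contact.
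\end{abstract}
\tableofcontents

\section{QGSW equations and main results}
\noindent In the quasi-geostrophic shallow-water model a scalar $\boldsymbol{q}$, the potential vorticity, is carried by the velocity that it induces:
\begin{equation}\label{QGSW}
(\textnormal{QGSW})_{\lambda}\left\lbrace\begin{array}{ll}
\partial_{t}\boldsymbol{q}+\mathbf{v}\cdot\nabla\boldsymbol{q}=0, &\quad (t,x)\in\R_{+}\times\R^{2},\\
\mathbf{v}=\nabla^{\perp}(\Delta-\lambda^{2})^{-1}\boldsymbol{q}, &\quad \nabla^\perp=(-\partial_2,\partial_1),\\
\boldsymbol{q}(0,\cdot)=\boldsymbol{q}_{0}.&
\end{array}\right.
\end{equation}
The model describes the slow motion of a thin rotating layer of fluid \cite{V17}. Interactions are exponentially screened beyond the Rossby radius $1/\lambda$, and $\lambda=0$ gives the Euler equations. A bounded datum with compact support generates a unique global solution. A vortex patch $\boldsymbol{q}_0=\mathbf{1}_{D_0}$ remains a patch, and its boundary keeps its H\"older regularity \cite{MMO26}.

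The long time motion of such patches is understood mainly near radial or straight equilibria. Dritschel, Hmidi and Renault \cite{DHR19} constructed $\m$-fold uniformly rotating patches, or \textit{V-states}, bifurcating from the unit disc at the angular velocity
\begin{equation}\label{Omega disc}
\Omega_{\m}(\lambda)=I_1(\lambda)K_1(\lambda)-I_{\m}(\lambda)K_{\m}(\lambda).
\end{equation}
For $\m$ large, Roulley \cite{R23} found two branches bifurcating from the annulus $A_b=\{b<|z|<1\}$. Their angular velocities $\Omega_{\m}^-(\lambda,b)<\Omega_{\m}^+(\lambda,b)$ are the roots of
\begin{equation}\label{Omega annulus}
\big(\Omega_{\m}(\lambda)-\Omega-b\Lambda_1\big)\big(\Lambda_1-b\,\Omega_{\m}(\lambda b)-b\,\Omega\big)+b\Lambda_{\m}^2=0,\qquad\Lambda_n:=I_n(\lambda b)K_n(\lambda).
\end{equation}
Stationary patches near annuli were obtained in \cite{BGR26}, quasi-periodic patches near the disc in \cite{HR21}, and global small perturbations of a straight front in \cite{YZ24}. For the Euler equations, global branches of V-states and V-states with corners are also known \cite{HMW20,HTZ26}.

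The aim of this paper is to describe the motion of vortices of \textit{arbitrary} shape when $\lambda$ is large. By scaling, this is the regime of structures much larger than the Rossby radius, such as the meanders of an ocean current. The flow is then confined to a thin jet along the boundary of the vortex. Formal expansions by Pratt \cite{P88}, Cushman-Roisin, Pratt and Ralph \cite{CPR93} and Nycander, Dritschel and Sutyrin \cite{NDS93} predict that, in the slow time $\tau=t/\lambda^3$, the boundary has the outward normal velocity
\begin{equation}\label{limit flow}
V_{\nn}=-\sigma\,\partial_s\kappa.
\end{equation}
Here $s$ is the arc length, with the vortex on the left, $\kappa$ is the curvature, and $\sigma>0$ depends on the profile of the jet. With a suitable origin for $s$, the law \eqref{limit flow} is the modified Korteweg--de Vries equation
$$\partial_\tau\kappa=\sigma\big(\partial_s^3\kappa+\tfrac32\kappa^2\partial_s\kappa\big).$$
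Goldstein and Petrich \cite{GP91,GP92} studied this curve flow and proposed it as a local model for vortex patches. It plays for fronts the role that the binormal flow plays for three-dimensional vortex filaments, where convergence to a general solution is the vortex filament conjecture, see \cite{JSe17}. To our knowledge, \eqref{limit flow} has not been rigorously derived from \eqref{QGSW}.

The periodic modified Korteweg--de Vries equation has global smooth solutions \cite{B93}. Hence any bounded open set $D(0)$ with smooth boundary evolves by \eqref{limit flow} until two of its boundary points meet, which may never happen. Area and perimeter are conserved. By a \textit{smooth solution on $[0,T]$} we mean such a family $(D(\tau))_{\tau\in[0,T]}$ without contact. The sets need not be connected or simply-connected.

A \textit{profile} is a nonincreasing function $Q:\R\to[0,1]$ equal to $1$ near $-\infty$ and to $0$ near $+\infty$. It may have jumps. Its stream function $\psi_*:=\frac12e^{-|\cdot|}\ast Q$ decreases strictly from $1$ to $0$, so $Q=f(\psi_*)$ with $f$ nondecreasing on $(0,1)$. We set
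\begin{equation}\label{def sigma}
\sigma:=\int_{\R}\psi_*'(r)^2dr,\qquad F^*(a):=\int_0^af,\qquad F(q):=\max_{0\leqslant a\leqslant1}\big(qa-F^*(a)\big),
\end{equation}
and we introduce the energy-Casimir functional
\begin{equation}\label{def H}
\mathcal{H}_\lambda(q):=\lambda\int_{\R^2}\Big(F(q)-\tfrac12\,q\,(1-\lambda^{-2}\Delta)^{-1}q\Big)dx,
\end{equation}
which is conserved by \eqref{QGSW}. Patches correspond to $Q=\mathbf{1}_{(-\infty,0)}$, for which $\sigma=\frac14$ and $F(q)=\frac q2$. Our main result is the following.

\begin{theo}\label{thm main}
Let $Q$ be a profile and let $(D(\tau))_{\tau\in[0,T]}$ be a smooth solution of \eqref{limit flow}, with $\sigma$ given by \eqref{def sigma}. There exists $C>0$ with the following property. Let $\lambda\geqslant1$ and let $\boldsymbol{q}_0:\R^2\to[0,1]$ be measurable, with compact support, and such that
$$\delta:=\|\boldsymbol{q}_0-\mathbf{1}_{D(0)}\|_{L^1}+\big(\mathcal{H}_\lambda(\boldsymbol{q}_0)-\sigma\Per D(0)\big)_+\leqslant1.$$
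Then the solution of \eqref{QGSW} satisfies
$$\sup_{0\leqslant\tau\leqslant T}\big\|\boldsymbol{q}(\lambda^3\tau)-\mathbf{1}_{D(\tau)}\big\|_{L^1}\leqslant C\big(\lambda^{-1}+\delta\big)^{\frac12}.$$
If $d_0$ is the signed distance to $\partial D(0)$, negative inside, then $\boldsymbol{q}_0=Q(\lambda d_0)$ has $\delta\leqslant C\lambda^{-1}$.
\end{theo}

For a smooth patch we control the boundary itself.

\begin{theo}\label{thm smooth}
Let $(D(\tau))_{\tau\in[0,T]}$ be a smooth solution of \eqref{limit flow} with $\sigma=\frac14$, and let $\mathbf{1}_{D^\lambda_t}$ be the solution of \eqref{QGSW} with datum $\mathbf{1}_{D(0)}$. Let $k\in\mathbb{N}$. For $\lambda$ large enough, corresponding components of $\partial D^\lambda_{\lambda^3\tau}$ and $\partial D(\tau)$ have constant speed parametrizations $\gamma^\lambda(\tau)$ and $\gamma^\infty(\tau)$ such that
$$\sup_{0\leqslant\tau\leqslant T}\|\gamma^\lambda(\tau)-\gamma^\infty(\tau)\|_{C^k}\leqslant C_k\lambda^{-2},$$
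with $C_k$ independent of $\lambda$.
\end{theo}

We next turn to V-states. A curve $\gamma$ rotates with angular velocity $\omega$ under \eqref{limit flow}, with $\sigma=\frac14$, if and only if
\begin{equation}\label{ring}
\kappa=2\omega|\gamma|^2+\textnormal{constant}.
\end{equation}
These curves are the equilibria of an elastic ring under uniform pressure \cite{TO67}, see also \cite{WD99}. To measure how close a boundary is to contact, let $\mathcal{A}(D)$ be the largest among the arc-chord constants of the components of $\partial D$ and the inverse distances between distinct components. We write $A_0$ for the unit disc and $\Omega_{\m}^+(\lambda,0):=\Omega_{\m}(\lambda)$.

\begin{theo}\label{thm Vstates}
Let $\m\geqslant2$, $k\geqslant7$, $b\in[0,1)$ and $M>\mathcal{A}(A_b)$. Fix a sign $\pm$, equal to $+$ if $b=0$. For $\lambda$ large enough there is a compact connected set $\mathscr{C}_\lambda$ of pairs $(\Omega,D)$, where $D$ is an $\m$-fold V-state of class $C^k$ with angular velocity $\Omega$, such that the following holds.
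\begin{enumerate}[label=(\roman*)]
\item $\mathscr{C}_\lambda$ contains $(\Omega_{\m}^\pm(\lambda,b),A_b)$ and no other radial element. The boundary components of all its elements have the same lengths as those of $A_b$.
\item The maximum of $\mathcal{A}$ on $\mathscr{C}_\lambda$ is equal to $M$.
\item Any sequence of elements of $\mathscr{C}_\lambda$ with $\lambda\to\infty$ has a subsequence along which $\lambda^3\Omega\to\omega$ and the boundaries converge in $C^k$. The limit of the outer boundary (for $+$) or of the inner boundary (for $-$) solves \eqref{ring}. The other boundary, if any, tends to a circle.
\item If $b=0$, $\m\geqslant3$ and $M$ is large enough, then $\mathscr{C}_\lambda$ contains V-states that are not star-shaped.
\end{enumerate}
\end{theo}

\begin{remark}
\begin{enumerate}[label=(\roman*)]
\item The speed of the jet is of order $1/\lambda$. The time interval in Theorems \ref{thm main} and \ref{thm smooth} therefore contains about $\lambda^2$ turns of the fluid around the vortex, and the shape changes by an amount of order one.
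\item One has $|\mathcal{H}_\lambda(q)-\mathcal{H}_\lambda(\widetilde q)|\leqslant2\lambda\|q-\widetilde q\|_{L^1}$. Thus the convergence in Theorem \ref{thm main} survives any modification of the datum, with values in $[0,1]$, of size $o(1/\lambda)$ in $L^1$. One may add filaments, holes or satellites.
\item The energy term in $\delta$ cannot be removed. All the data $Q(\lambda d_0)$ tend to $\mathbf{1}_{D(0)}$, while $\sigma$ takes every value in $(0,\frac14]$ as $Q$ varies.
\item Theorem \ref{thm Vstates} accounts for the pinched V-states computed in \cite{PD12,DHR19}. Point (iv) contrasts with the global Euler branches of \cite{HMW20}, which consist of polar graphs.
\item We make no claim after the first contact in \eqref{limit flow}, and we do not identify the end of the branches at a fixed value of $\lambda$.
\end{enumerate}
\end{remark}

Let us explain the proofs. In Section \ref{sec setting} we show that \eqref{def H}, a functional of Arnold's type \cite{A66}, is the sum of a nonnegative term and of a Modica--Mortola energy \cite{MM77} of the stream function. Static limits of related nonlocal energies are studied in \cite{AB98}. We also observe that the weak form of \eqref{QGSW} involves only the stress tensor of this energy.

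In Section \ref{sec modulated} we compare the solution with $D(\tau)$ through the quantity
$$\mathcal{H}_\lambda(q)-\sigma\int q\,\dv\xi\,dx,$$
where $\xi$ extends the normal to $\partial D(\tau)$. Quantities of this kind were used by Jerrard and Smets \cite{JSm15} for the binormal flow, and by Fischer, Laux and Simon \cite{FLS20} for the Allen--Cahn equation. We borrow the coercivity estimates from the latter work. In our problem there is no dissipation to absorb errors, and the reference velocity is forced to be $\sigma\nabla^\perp\dv\xi$. The key point is that one choice of the quadratic decay of $|\xi|$, depending on the curvature, makes this velocity transport the distance function up to second order.

In Section \ref{sec smooth} we write the contour dynamics in terms of the tangent angle, as in \cite{HLS94}, and prove Sobolev estimates that are uniform in $\lambda$. In Section \ref{sec Vstates} the same estimates turn the equation of V-states into a regular perturbation of \eqref{ring}, and we conclude by a degree argument.

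\medskip
\noindent We use the following notation.
\begin{enumerate}[label=\textbullet]
\item We set $\eps:=1/\lambda$ and identify $\R^2$ with $\mathbb{C}$. The constants in $\lesssim$ and $O(\cdot)$ never depend on $\eps$.
\item On an oriented boundary, $\tg=e^{\ii\theta}$ is the unit tangent, $\nn=-\ii\tg$ is the outward normal and $\kappa=\partial_s\theta$. Thus $\partial_s\tg=-\kappa\nn$ and $\partial_s\nn=\kappa\tg$. The mean value of $g$ on a closed curve is $\langle g\rangle$.
\end{enumerate}

\section{Functional settings}\label{sec setting}
\subsection{The equation in slow time}
Let $q(\tau):=\boldsymbol{q}(\eps^{-3}\tau)$. Then \eqref{QGSW} becomes
\begin{equation}\label{slow}
\partial_\tau q=\eps^{-1}\nabla^\perp\psi\cdot\nabla q,\qquad\psi-\eps^2\Delta\psi=q.
\end{equation}
For the data of Theorem \ref{thm main}, $q(\tau)$ is a compactly supported rearrangement of $\boldsymbol{q}_0$, continuous in time with values in $L^1$. The function $\psi$ takes its values in $[0,1]$, belongs to $W^{2,p}$ for $1<p<\infty$, and decays exponentially together with its gradient. Since $q$ is Lipschitz in time with values in $H^{-1}$, we have $\frac{d}{d\tau}\int q\psi=-2\eps^{-1}\int q\,\nabla^\perp\psi\cdot\nabla\psi=0$. Hence $\mathcal{H}:=\mathcal{H}_\lambda(q(\tau))$ is constant.

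\begin{lem}\label{lem weak}
For any smooth function $\varphi(\tau,x)$ with compact support in $x$,
$$\frac{d}{d\tau}\int q\varphi\,dx=\int q\,\partial_\tau\varphi\,dx+\eps\int\nabla\psi\cdot D(\nabla^\perp\varphi)\nabla\psi\,dx.$$
\end{lem}
\begin{proof}
The transport term contributes $-\eps^{-1}\int(\psi-\eps^2\Delta\psi)\nabla^\perp\psi\cdot\nabla\varphi$. As $\psi\nabla^\perp\psi$ is divergence-free, this equals $-\eps\int\Delta\psi\,\nabla\psi\cdot\nabla^\perp\varphi$. Integrate by parts and use $\dv\nabla^\perp\varphi=0$.
\end{proof}

\subsection{Structure of the conserved functional}
Fix a profile $Q$. There is $a_0\in(0,\frac14]$ such that $f=0$ on $(0,2a_0)$ and $f=1$ on $(1-2a_0,1)$. For $q,a\in[0,1]$ we define
$$W(a):=\tfrac12a^2-F^*(a),\qquad G(q,a):=F(q)+F^*(a)-qa.$$
From $\psi_*''=\psi_*-Q=W'(\psi_*)$ we get $W(\psi_*)=\frac12(\psi_*')^2$. Therefore
$$W>0\ \textnormal{ on }(0,1),\qquad W(0)=W(1)=0,\qquad\sigma=\int_0^1\sqrt{2W(a)}\,da.$$
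By the definition of $F$ and the convexity of $F^*$, we have $G\geqslant0$ and $G(f(a),a)=0$. Testing the maximum in \eqref{def sigma} with $2a_0$ and $1-2a_0$ gives
\begin{equation}\label{gap}
G(q,a)\geqslant a_0q\ \textnormal{ if }a\leqslant a_0,\qquad G(q,a)\geqslant a_0(1-q)\ \textnormal{ if }a\geqslant1-a_0.
\end{equation}

\begin{lem}\label{lem energy}
Let $q:\R^2\to[0,1]$ have compact support, and set $\psi=(1-\eps^2\Delta)^{-1}q$ and $u:=\sigma^{-1}\int_0^\psi\sqrt{2W}$.
\begin{enumerate}[label=(\roman*)]
\item For any $\phi\in H^1(\R^2;[0,1])$ we have, with equality when $\phi=\psi$,
$$\mathcal{H}_\lambda(q)\leqslant\int\Big(\frac\eps2|\nabla\phi|^2+\frac{W(\phi)}{\eps}+\frac{G(q,\phi)}{\eps}\Big)dx.$$
\item $\|q-u\|_{L^1}+\int u(1-u)\,dx\lesssim\eps\mathcal{H}_\lambda(q)$.
\item $\mathcal{H}_\lambda(Q(\lambda d_0))\leqslant\sigma\Per D(0)+C\eps$ and $\|Q(\lambda d_0)-\mathbf{1}_{D(0)}\|_{L^1}\leqslant C\eps$.
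\end{enumerate}
\end{lem}
\begin{proof}
\textbf{(i)} The right-hand side is $\eps^{-1}\int\big(F(q)+\frac12\phi^2+\frac{\eps^2}2|\nabla\phi|^2-q\phi\big)$. It exceeds $\mathcal{H}_\lambda(q)$ by exactly
$$\frac1{2\eps}\int\big((\phi-\psi)^2+\eps^2|\nabla(\phi-\psi)|^2\big)dx.$$
\textbf{(ii)} Write $\mathcal{H}=\mathcal{H}_\lambda(q)$. By (i), the set $\{\frac{a_0}2\leqslant\psi\leqslant1-\frac{a_0}2\}$ has measure $O(\eps\mathcal{H})$. By (i) and \eqref{gap}, $\int_{\{\psi\leqslant a_0\}}q\lesssim\eps\mathcal{H}$. Let $\chi_0$ be a cut-off function equal to $1$ on $[0,\frac{a_0}2]$ and to $0$ on $[a_0,1]$. Multiplying $\psi-\eps^2\Delta\psi=q$ by $\chi_0(\psi)$, we find
$$\int\psi\chi_0(\psi)=\int q\chi_0(\psi)-\eps^2\int\chi_0'(\psi)|\nabla\psi|^2\lesssim\eps\mathcal{H}.$$
So $q$ and $\psi$ have integrals $O(\eps\mathcal{H})$ on $\{\psi\leqslant\frac{a_0}2\}$. The same argument applies to $1-q$ and $1-\psi$ on $\{\psi\geqslant1-\frac{a_0}2\}$. We conclude by using $0\leqslant u\lesssim\psi$ and $0\leqslant1-u\lesssim1-\psi$.\\
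\textbf{(iii)} Take $\phi=\psi_*(d_0/\eps)$ in (i). The term $G$ vanishes and the bound is $\eps^{-1}\int\psi_*'(d_0/\eps)^2dx$. For small $r$ the level set $\{d_0=r\}$ has length $\Per D(0)+O(r)$, and $\psi_*'$ decays exponentially. The coarea formula gives the first estimate. For the second one, the two functions coincide outside a strip of width $O(\eps)$ around $\partial D(0)$.
\end{proof}

\subsection{Boundary equations}\label{sec boundary}
For a patch $q=\mathbf{1}_D$, the velocity in slow time is
$$-\eps^{-1}\nabla^\perp\psi(x)=\int_{\partial D}J\big(|x-\gamma(s')|\big)e^{\ii\theta(s')}ds',\qquad J(r):=\frac{1}{2\pi\eps^3}K_0\Big(\frac r\eps\Big).$$
Its component along the inward normal $\ii\tg$ at the boundary point $\gamma(s)$ is
\begin{equation}\label{def U}
U(s):=\int_{\partial D}J\big(|\gamma(s)-\gamma(s')|\big)\sin\big(\theta(s')-\theta(s)\big)ds'.
\end{equation}
We parametrize each component of $\partial D$ by $\alpha\in\R/2\pi\mathbb{Z}$ with constant speed $\ell$. Then $s=\ell\alpha$ and $\theta=\pm\alpha+\vartheta$ with $\vartheta$ periodic. Norms of $\vartheta$ are summed over the components. Let $\chi$ be a smooth even cut-off function, supported in $[-1,1]$ and equal to $1$ near $0$. On each component we split
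\begin{equation}\label{split}
U=\mathcal{L}\vartheta+\mathcal{N},\qquad\mathcal{L}\vartheta(s):=\int_{\R}\chi(h/\ell)J(|h|)\big(\vartheta(s+h)-\vartheta(s)\big)dh.
\end{equation}
The operator $\mathcal{L}$ has order two at frequencies below $1/\eps$, and order zero above. The next proposition gives estimates that are uniform across this transition. It is proved in Appendix \ref{app proof}.

\begin{prop}\label{prop operator}
Let $k\geqslant7$ and $M\geqslant1$. Consider boundaries with a fixed number of components such that $\mathcal{A}\leqslant M$, $M^{-1}\leqslant\ell\leqslant M$ and $\|\vartheta\|_{H^{k-1}}\leqslant M$. For small $\eps$ the following holds, with constants depending on $k$ and $M$.
\begin{enumerate}[label=(\roman*)]
\item $\mathcal{L}e^{\ii\zeta s}=-l(\zeta)e^{\ii\zeta s}$, where $l$ is real and even. The function $l(\zeta)/\zeta$ vanishes at $0$ and is Lipschitz on $\R$, uniformly in $\eps$. Moreover $|l(\zeta)^{-1}-4\zeta^{-2}|\lesssim\eps^2$ for $|\zeta|\geqslant1/M$.
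\item $\|\mathcal{N}\|_{H^j}\lesssim1+\|\vartheta\|_{H^j}$ for $j\in\{k-1,k\}$. For smooth boundaries, on each component,
$$\Big|\int\partial_s^k\vartheta\;\partial_s^{k+1}\mathcal{N}\,ds\Big|\lesssim1+\|\vartheta\|_{H^k}^2.$$
\item Assume in addition that $\|\vartheta\|_{H^k}\leqslant M$. Then $\|U-\frac14\partial_s\kappa\|_{H^{k-4}}\lesssim\eps^2$. When the lengths and the centers $\langle\gamma\rangle$ are fixed, $\vartheta\mapsto\mathcal{N}$ is of class $C^1$ on $H^k$. This map and its differential are $O(1)$ with values in $H^k$, and $O(\eps)$ with values in $H^{k-1}$.
\end{enumerate}
\end{prop}

We shall also use an elementary commutator bound. Let $p$ be real, odd and Lipschitz, and let $\mathcal{P}$ be the Fourier multiplier with symbol $\ii p$. For real periodic functions $a$ and $g$,
\begin{equation}\label{commutator}
\Big|\int a\,g\,\mathcal{P}g\,ds\Big|\lesssim\|p'\|_{L^\infty}\|a\|_{H^2}\|g\|_{L^2}^2.
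\end{equation}
Indeed $\mathcal{P}$ is skew-adjoint, so the integral is $\frac12\int g\,[a,\mathcal{P}]g$. In the Fourier basis the entries of the commutator are bounded by $\|p'\|_{L^\infty}|\zeta-\zeta'||\widehat a(\zeta-\zeta')|$, and Young's inequality applies.

\section{Modulated energy}\label{sec modulated}
In this section we prove Theorem \ref{thm main}. The constants depend only on $Q$ and on $(D(\tau))_{\tau\in[0,T]}$. Let $d(\tau,\cdot)$ be the signed distance to $\partial D(\tau)$, negative inside, and let $\varrho:=\min(|d|,1)$.

\subsection{Extension of the normal}
\begin{prop}\label{prop calibration}
There exist $c>0$ and a smooth vector field $\xi$ on $[0,T]\times\R^2$, with compact support and equal to $\nn$ on $\partial D(\tau)$, such that the following holds. Set
$$V:=\sigma\nabla^\perp\dv\xi,\qquad S:=\tfrac12(DV+DV^{\top}),\qquad\Xi:=(\partial_\tau+V\cdot\nabla)\xi+DV^{\top}\xi-(\xi\cdot S\xi)\xi.$$
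Then
\begin{equation}\label{calibration}
|\xi|\leqslant1-c\varrho^2,\qquad|\xi\cdot S\xi|\lesssim\varrho,\qquad|\Xi|\lesssim\varrho^2.
\end{equation}
\end{prop}
\begin{proof}
Near $\partial D(\tau)$ we extend $\kappa$ as a constant along the normals. Choose a constant $A\geqslant1+\frac34\max\kappa^2$ and set
$$\xi:=\chi(d/r_0)\Big(1-\big(A-\tfrac34\kappa^2\big)d^2\Big)\nabla d.$$
Here $r_0$ is so small that $d$ is smooth on $\{|d|\leqslant2r_0\}$ and $Ar_0^2\leqslant1$. The first bound in \eqref{calibration} is clear. The other two only need to be checked where $\chi(d/r_0)=1$.

Since $\Delta d=\kappa/(1+\kappa d)$, we have there
$$\dv\xi=\kappa-\kappa^2d-2\big(A-\tfrac34\kappa^2\big)d+O(d^2)=\kappa+\big(\tfrac12\kappa^2-2A\big)d+O(d^2).$$
Consequently, on $\partial D(\tau)$,
$$V=\sigma\big(\tfrac12\kappa^2-2A\big)\tg-\sigma\,\partial_s\kappa\,\nn,\qquad\tg\cdot\partial_sV=\sigma\kappa\,\partial_s\kappa-\sigma\kappa\,\partial_s\kappa=0.$$
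As $V$ is divergence-free, the last identity gives $\nn\cdot S\nn=0$ on $\partial D(\tau)$. This proves the second bound.

Denote $\partial_\tau+V\cdot\nabla$ by a dot. The normal component of $V$ is the velocity \eqref{limit flow}, so $\dot d=0$ on $\partial D(\tau)$. Differentiating $\dot d$ and using $|\nabla d|=1$, we obtain
\begin{equation}\label{grad ddot}
\nabla\dot d=(\partial_\tau+V\cdot\nabla)\nabla d+DV^\top\nabla d,\qquad\nabla d\cdot\nabla\dot d=\nabla d\cdot S\nabla d.
\end{equation}
Hence the normal derivative of $\dot d$ also vanishes on $\partial D(\tau)$, and $\dot d=d^2r$ for some smooth function $r$.

The difference $\xi-\nabla d$ is $d^2$ times a smooth field, so it is $O(d^2)$ together with its dot derivative. We may therefore replace $\xi$ by $\nabla d$ in the expression of $\Xi$, keeping the same $V$, at the cost of an error $O(d^2)$. By \eqref{grad ddot},
$$\Xi=\nabla\dot d-(\nabla d\cdot\nabla\dot d)\nabla d+O(d^2).$$
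Since $\nabla\dot d=2dr\nabla d+O(d^2)$, the third bound follows.
\end{proof}

\subsection{The Gronwall inequality}
Let $q$ be the solution of \eqref{slow} and let $u$ be as in Lemma \ref{lem energy}. Since $\delta\leqslant1$, we have $\mathcal{H}\lesssim1$. Define
$$\mathcal{E}(\tau):=\mathcal{H}-\sigma\int q\dv\xi\,dx,\qquad\mathcal{E}_+(\tau):=\mathcal{H}-\sigma\int u\dv\xi\,dx.$$
The first quantity is easy to differentiate and the second one is coercive. By Lemma \ref{lem energy}-(ii) and the identity $\int_{D(0)}\dv\xi=\Per D(0)$,
\begin{equation}\label{E initial}
|\mathcal{E}-\mathcal{E}_+|\lesssim\eps,\qquad\mathcal{E}(0)\leqslant C\delta.
\end{equation}
We introduce
$$e_1:=\sqrt\eps\,|\nabla\psi|,\qquad e_2:=\sqrt{2W(\psi)/\eps},\qquad\nu:=-\frac{\nabla\psi}{|\nabla\psi|},\qquad d\mu:=e_1e_2\,dx=\sigma|\nabla u|\,dx,$$
where $\nu$ is any unit vector when $\nabla\psi=0$. The total mass of $\mu$ is at most $\mathcal{H}$. For any smooth field $B$ with compact support,
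\begin{equation}\label{by parts}
\sigma\int u\dv B\,dx=\int B\cdot\nu\,d\mu.
\end{equation}
Thus Lemma \ref{lem energy}-(i) gives
$$\mathcal{E}_+\geqslant\frac12\int(e_1-e_2)^2dx+\int(1-\xi\cdot\nu)\,d\mu.$$
The bounded function $e_3:=|\nu-\xi|+\varrho$ satisfies $e_3^2\lesssim1-\xi\cdot\nu$, by the first bound in \eqref{calibration}. Using also $e_1^2\leqslant2e_1e_2+(e_1-e_2)^2$, we arrive at
\begin{equation}\label{coercive}
\int(e_1-e_2)^2dx+\int(1-\xi\cdot\nu)\,d\mu+\int e_3^2\,d\mu+\int e_1^2e_3^2\,dx\lesssim\mathcal{E}_+.
\end{equation}

\begin{prop}\label{prop gronwall}
We have $\mathcal{E}_+(\tau)\lesssim\eps+\delta$ for all $\tau\in[0,T]$.
\end{prop}
\begin{proof}
Apply Lemma \ref{lem weak} with $\varphi=\sigma\dv\xi$, for which $\nabla^\perp\varphi=V$. Since $\mathcal{H}$ is constant, Lemma \ref{lem energy}-(ii) and \eqref{by parts} yield
$$\mathcal{E}'=-\int\partial_\tau\xi\cdot\nu\,d\mu-\int e_1^2\;\nu\cdot S\nu\,dx+O(\eps).$$
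The second bound in \eqref{calibration} implies $|\nu\cdot S\nu|\lesssim e_3$. By the Cauchy--Schwarz inequality and \eqref{coercive},
$$\Big|\int(e_1^2-e_1e_2)\,\nu\cdot S\nu\,dx\Big|\lesssim\int|e_1-e_2|\,e_1e_3\,dx\lesssim\mathcal{E}_+.$$
So we may replace $e_1^2dx$ by $d\mu$. Next, we have the identity
$$\nu\cdot S\nu=\big(2S\xi-(\xi\cdot S\xi)\xi\big)\cdot\nu+(\nu-\xi)\cdot S(\nu-\xi)-(\xi\cdot S\xi)(1-\xi\cdot\nu).$$
The last two terms are controlled by \eqref{coercive}. Therefore
$$\mathcal{E}'=-\int\big(\partial_\tau\xi+2S\xi-(\xi\cdot S\xi)\xi\big)\cdot\nu\,d\mu+O(\mathcal{E}_++\eps).$$
The field in parentheses is equal to $\Xi-B$, with $B:=(V\cdot\nabla)\xi-(\xi\cdot\nabla)V$. Because $V=\sigma\nabla^\perp\dv\xi$,
$$\dv B=V\cdot\nabla\dv\xi-\xi\cdot\nabla\dv V=0.$$
Hence $B$ does not contribute, by \eqref{by parts}. Finally $|\Xi|\lesssim\varrho^2\leqslant e_3^2$, and we obtain $\mathcal{E}'\leqslant C(\mathcal{E}_++\eps)$. The result follows from \eqref{E initial} and Gronwall's lemma.
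\end{proof}

\subsection{Proof of Theorem \ref{thm main}}
Set $\eta:=(\eps+\delta)^{1/2}$. We may assume that $\eta$ is small, because the norm to be estimated is at most $2|D(0)|+1$. By Proposition \ref{prop gronwall}, \eqref{coercive} and the Cauchy--Schwarz inequality,
$$\int\varrho\,|\nabla u|\,dx\lesssim\eta.$$
Fix an open ball $\mathcal{B}$ containing the closures of all the sets $D(\tau)$. Let $O(\tau)$ be a connected component of $\mathcal{B}\setminus\partial D(\tau)$, followed continuously in time, and let $\bar u(\tau)$ be the mean value of $u$ on it. The weighted Poincar\'e inequality on bounded Lipschitz domains \cite{BS88} gives
$$\|u-\bar u\|_{L^1(O)}\lesssim\int_O\operatorname{dist}(x,\partial O)|\nabla u|\,dx\lesssim\eta.$$
The constant is uniform in $\tau$ since $O(\tau)$ varies smoothly. Together with Lemma \ref{lem energy}-(ii), this shows that $\bar u(1-\bar u)\lesssim\eta$. At each time, $\bar u$ is therefore within $C\eta$ of $0$ or of $1$.

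The function $\bar u$ is continuous, and at $\tau=0$ it is close to the value of $\mathbf{1}_{D(0)}$ on $O(0)$. It must stay within $C\eta$ of that value. Summing over the components, we get $\|q-\mathbf{1}_{D(\tau)}\|_{L^1(\mathcal{B})}\lesssim\eta$. Outside the ball we use the conservation of $\int q$ and of $|D(\tau)|$:
$$\int_{\R^2\setminus\mathcal{B}}q\,dx\leqslant\Big|\int\boldsymbol{q}_0\,dx-|D(0)|\Big|+\|q-\mathbf{1}_{D(\tau)}\|_{L^1(\mathcal{B})}\lesssim\eta.$$
This proves the estimate. The last assertion of the theorem is Lemma \ref{lem energy}-(iii).\qed

\section{Convergence of smooth patches}\label{sec smooth}
We now prove Theorem \ref{thm smooth}. For fixed $\eps$, the kernel $J$ is a logarithm times a smooth function, plus a smooth function. The classical theory of contour dynamics \cite[Chap. 8]{MB02} therefore applies, see also \cite{MMO26}. The boundary is smooth for a short time, and it remains smooth as long as $\mathcal{A}$ and its Sobolev norms stay bounded. What we need are bounds independent of $\eps$.

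We move each component by $\partial_\tau\gamma=(Y+\ii U)e^{\ii\theta}$, with a tangential velocity $Y$ that keeps the speed independent of $\alpha$. Differentiating with respect to $\alpha$ gives
\begin{equation}\label{theta eq}
\partial_\tau\theta=\partial_sU+Y\kappa,\qquad\partial_\tau\ell=-\ell\langle\kappa U\rangle,\qquad\partial_sY=\kappa U-\langle\kappa U\rangle,\qquad\langle Y\rangle=0,
\end{equation}
where the last condition is a normalization. We parametrize $\partial D(\tau)$ by $\gamma^\infty$ in the same way, with the same initial value and with $\frac14\partial_s\kappa$ in place of $U$.

\begin{lem}\label{lem Hk}
Under the hypotheses of Proposition \ref{prop operator}, a smooth solution of \eqref{theta eq} satisfies
$$\frac{d}{d\tau}\|\partial_\alpha^k\vartheta\|_{L^2}^2\lesssim1+\|\vartheta\|_{H^k}^2.$$
\end{lem}
\begin{proof}
The operators $\partial_s$ and $\partial_\alpha$ differ by a bounded factor which depends only on time. Set $g:=\partial_s^k\vartheta$. It suffices to bound the scalar product of $g$ with $\partial_s^{k+1}U+\partial_s^k(Y\kappa)$. The term $\partial_s\mathcal{L}g$ does not contribute, since $\partial_s\mathcal{L}$ is skew-adjoint. The term $\partial_s^{k+1}\mathcal{N}$ is covered by Proposition \ref{prop operator}-(ii).

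For the remaining term, Proposition \ref{prop operator}-(i)-(ii) gives
$$\|U\|_{H^{k-3}}+\|Y\|_{H^{k-2}}\lesssim1,\qquad\|U\|_{H^{k-2}}+\|Y\|_{H^{k-1}}\lesssim1+\|\vartheta\|_{H^k}.$$
By the Leibniz rule, up to errors bounded in $L^2$ by $C(1+\|\vartheta\|_{H^k})$,
$$\partial_s^k(Y\kappa)\simeq Y\partial_sg+\kappa\,\partial_s^{k-1}(\kappa U)\simeq Y\partial_sg+\kappa^2\mathcal{L}\partial_s^{-1}g.$$
We integrate by parts in the term containing $Y$. The operator $\mathcal{L}\partial_s^{-1}$ has the symbol $\ii\,l(\zeta)/\zeta$, so the last term is handled by \eqref{commutator}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm smooth}]
Choose $\eta_0>0$ so small that $\mathcal{A}$, $\ell$, $1/\ell$ and $\|\vartheta\|_{H^6}$ are bounded for all boundaries at $H^7$ distance at most $\eta_0$ from some $\gamma^\infty(\tau)$. Let $[0,T_\eps]\subset[0,T]$ be the maximal interval on which $\|\gamma-\gamma^\infty\|_{H^7}\leqslant\eta_0$.

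Applying Lemma \ref{lem Hk} successively with $k=7,8,\ldots$, we bound every Sobolev norm of $\vartheta$ on this interval, uniformly in $\eps$. Proposition \ref{prop operator}-(iii) then gives $U=\frac14\partial_s\kappa+O(\eps^2)$ in every $H^j$. Since $\langle\kappa\partial_s\kappa\rangle=0$, we deduce from \eqref{theta eq} that $\ell=\ell_0+O(\eps^2)$, where $\ell_0$ is the initial speed. Moreover, in every $H^j$,
$$\partial_\tau\theta=\frac1{4\ell_0^3}\Big(\partial_\alpha^3\theta+\tfrac12(\partial_\alpha\theta)^3-\tfrac12\big\langle(\partial_\alpha\theta)^2\big\rangle\partial_\alpha\theta\Big)+O(\eps^2).$$
The angle $\theta^\infty$ solves the same equation without error. The difference $\widetilde\theta:=\theta-\theta^\infty$ vanishes initially and satisfies
$$\partial_\tau\widetilde\theta=\frac1{4\ell_0^3}\partial_\alpha^3\widetilde\theta+a_1\partial_\alpha\widetilde\theta+a_2(\tau)\partial_\alpha\theta^\infty+O(\eps^2).$$
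Here $a_1$ is real and bounded in every $C^j$, and $|a_2|\lesssim\|\widetilde\theta\|_{H^1}$. The standard $H^j$ energy estimate gives $\|\widetilde\theta\|_{H^j}\lesssim\eps^2$ for all $j\geqslant1$. Integrating $\partial_\tau\gamma=(Y+\ii U)e^{\ii\theta}$ in time, we obtain $\|\gamma-\gamma^\infty\|_{H^j}\lesssim\eps^2$ on $[0,T_\eps]$. For small $\eps$ this forces $T_\eps=T$, and the theorem follows.
\end{proof}

\section{Bifurcation up to near contact}\label{sec Vstates}
Fix $\m\geqslant2$ and $k\geqslant7$. Let $\mathbb{X}$ be the space of real, odd, $\frac{2\pi}{\m}$-periodic functions of class $H^k$. For $\vartheta\in\mathbb{X}$ we set $\theta:=\alpha+\frac\pi2+\vartheta$. The frequencies of $e^{\ii\theta}$ lie in $1+\m\mathbb{Z}$, so this function has a periodic primitive $\gamma[\vartheta]$ with zero mean. This is a closed curve of length $2\pi$ which satisfies
$$\gamma\big(\alpha+\tfrac{2\pi}{\m}\big)=e^{2\ii\pi/\m}\gamma(\alpha),\qquad\gamma(-\alpha)=\overline{\gamma(\alpha)}.$$

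\subsection{Elastic rings}
The derivative of \eqref{ring} is $\partial_s\kappa=4\omega\re(\gamma e^{-\ii\theta})$. For $\gamma=\gamma[\vartheta]$ it can be written
\begin{equation}\label{fixed limit}
\vartheta=\omega\mathcal{K}(\vartheta),\qquad\mathcal{K}(\vartheta):=4\partial_\alpha^{-2}\re\big(\gamma[\vartheta]e^{-\ii\theta}\big).
\end{equation}
The map $\mathcal{K}:\mathbb{X}\to\mathbb{X}$ is smooth and gains two derivatives, and $\mathcal{K}(0)=0$. The variation of $\gamma[\vartheta]$ at $0$ in the direction $\sin n\alpha$ is $\frac{e^{\ii(n+1)\alpha}}{2(n+1)}+\frac{e^{-\ii(n-1)\alpha}}{2(n-1)}$. It follows that
\begin{equation}\label{DK}
D\mathcal{K}(0)\sin n\alpha=\omega_n^{-1}\sin n\alpha,\qquad\omega_n:=\frac{n^2-1}{4}.
\end{equation}
A solution of \eqref{fixed limit} with $\vartheta\neq0$ has $\omega\neq0$. The function $P:=\gamma e^{-\ii\theta}$ satisfies $\partial_sP=1-\ii\kappa P$, $4\omega\re P=\partial_s\kappa$ and $\im P=-\gamma\cdot\nn$. Taking the imaginary part of the first equation, and then its real part, we find a constant $\beta$ such that
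\begin{equation}\label{ODE}
4\omega\,\gamma\cdot\nn=\tfrac12\kappa^2+\beta,\qquad\kappa''+\tfrac12\kappa^3+\beta\kappa=4\omega.
\end{equation}
In particular the curve is analytic, and $y:=\kappa'$ is a nonzero solution of
\begin{equation}\label{Sturm}
y''+\big(\tfrac32\kappa^2+\beta\big)y=0,\qquad y(0)=y(\pi/\m)=0.
\end{equation}
Let $\Sigma$ consist of the point $(\omega_{\m},0)$ and of all the solutions $(\omega,\vartheta)$ of \eqref{fixed limit} such that $\omega>0$ and $\kappa'$ has no zero in $(0,\pi/\m)$.

\begin{lem}\label{lem rings}
\begin{enumerate}[label=(\roman*)]
\item $\Sigma$ is closed. Each of its points has a neighborhood in which all the solutions of \eqref{fixed limit} with $\vartheta\neq0$ belong to $\Sigma$.
\item For every $M$, the set $\Sigma\cap\{\mathcal{A}\leqslant M\}$ is compact. So is the set of elements of $\Sigma$ with $\gamma\cdot\nn\geqslant0$ everywhere.
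\item If $\m\geqslant3$, then $\mathcal{A}$ is bounded on the set of embedded elements of $\Sigma$ with $\gamma\cdot\nn\geqslant0$ everywhere.
\end{enumerate}
\end{lem}
\begin{proof}
\textbf{(i)} Consider solutions with $\vartheta_j\neq0$ which converge to $(\omega,\vartheta)$. If $\vartheta\neq0$, then $\omega\neq0$ and the zeros of $\kappa'$ are simple by \eqref{Sturm}. The sign of $\omega$ and the number of zeros are then the same for large $j$ and in the limit. If $\vartheta=0$, then by compactness and \eqref{DK} we have $\omega=\omega_{n\m}$ for some $n\geqslant1$, and the limit points of $\vartheta_j/\|\vartheta_j\|$ are nonzero multiples of $\sin n\m\alpha$. So $\kappa_j'$ has exactly $n-1$ zeros in $(0,\pi/\m)$ for large $j$. Both assertions follow.\\
\textbf{(ii)} Let $\kappa_*:=\max|\kappa|\geqslant1$. Testing \eqref{Sturm} with $\sin\m s$ on $(0,\pi/\m)$ shows that $\frac32\kappa^2+\beta-\m^2$ vanishes somewhere. Hence $|\beta|\lesssim\kappa_*^2$, and averaging \eqref{ODE} gives $\omega\lesssim\kappa_*^3$. In view of \eqref{fixed limit}, it suffices to bound $\kappa_*$.

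Suppose that $\kappa_*\to\infty$ along a sequence. The maximum is reached at $0$ or $\pi/\m$, and $\kappa$ is even about these points. Put the origin of $s$ there and dilate the curve by $\kappa_*$. A subsequence of the curvatures converges locally to a bounded solution of
$$\widetilde\kappa''+\tfrac12\widetilde\kappa^3+\widetilde\beta\widetilde\kappa=4\widetilde\omega\quad\textnormal{on }\R,\qquad|\widetilde\kappa(0)|=1,\quad\widetilde\kappa'(0)=0.$$
This solution is monotone on $\R_+$, so it has a limit $\kappa_\infty$ at infinity, where its derivatives tend to zero.

We claim that $\kappa_\infty=0$. In the case $\mathcal{A}\leqslant M$, the limit curve has arc-chord constant at most $M$. If $\kappa_\infty\neq0$, its far arcs of length $2\pi/|\kappa_\infty|$ would be almost closed, which is impossible. In the case $\gamma\cdot\nn\geqslant0$, we have $\frac32\kappa^2+\beta\geqslant\kappa^2$ by \eqref{ODE}. If $\kappa_\infty\neq0$, Sturm's comparison theorem applied to \eqref{Sturm} would give a zero of $\kappa'$ in $(0,\pi/\m)$. This proves the claim.

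It follows that $\widetilde\omega=0$ and $(\widetilde\kappa')^2+\frac14\widetilde\kappa^4+\widetilde\beta\widetilde\kappa^2=0$. Thus $\widetilde\beta=-\frac14$ and $|\widetilde\kappa(s)|=1/\cosh(s/2)$. In the second case this contradicts $\frac12\widetilde\kappa^2+\widetilde\beta\geqslant0$. In the first case the limit curve is similar to Euler's loop $s\mapsto(s-2\tanh s,\,2/\cosh s)$. This curve has a double point, again a contradiction.\\
\textbf{(iii)} By (ii), any sequence of such curves has a subsequence converging to an analytic curve with $\gamma\cdot\nn\geqslant0$. The limit avoids the origin. Otherwise, since $\m\geqslant3$, it would cross itself transversally there by symmetry, and the approximating curves would not be embedded. Its polar angle is analytic and nondecreasing, and increases by $2\pi$ over a period. It is therefore strictly increasing. The limit is then embedded, so $\mathcal{A}$ is bounded along the subsequence.
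\end{proof}

\subsection{Proof of Theorem \ref{thm Vstates}}
We treat the case $b>0$ with the sign $+$. For the sign $-$ the two boundaries exchange their roles, with $-b^3\omega$ in place of $\omega$. For $b=0$ the inner boundary is omitted.

\medskip
\noindent$\blacktriangleright$ \textbf{Step 1 : The equation.} We look for a domain bounded by $\gamma[\vartheta_1]$ and $b\,\overline{\gamma[\vartheta_2]}$, with $(\vartheta_1,\vartheta_2)\in\mathbb{X}^2$. It rotates with angular velocity $\Omega=\eps^3\omega$ if and only if
$$U=\omega\re(\gamma e^{-\ii\theta})$$
on both curves. Both sides are odd and $\frac{2\pi}{\m}$-periodic in $\alpha$. We use \eqref{split} and apply $\mathcal{L}^{-1}$. By Proposition \ref{prop operator}-(i), $\mathcal{L}^{-1}=4\partial_s^{-2}+O(\eps^2)$ in operator norm on $\mathbb{X}$. In particular $\|\mathcal{L}^{-1}g\|_{H^k}\lesssim\|g\|_{H^{k-2}}+\eps^2\|g\|_{H^k}$. The equation becomes
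\begin{equation}\label{fixed eps}
(\vartheta_1,\vartheta_2)=\big(\omega\mathcal{K}(\vartheta_1),\,-b^3\omega\mathcal{K}(\vartheta_2)\big)+\mathcal{R}_\eps(\omega,\vartheta_1,\vartheta_2).
\end{equation}
By Proposition \ref{prop operator}-(iii), $\mathcal{R}_\eps=O(\eps)$ in $C^1$ norm on every bounded set on which $\mathcal{A}$ is bounded. Also $\mathcal{R}_\eps(\omega,0,0)=0$, because the annulus is stationary. We call \textit{trivial} the solutions $(\omega,0,0)$, and \textit{limit system} the equation \eqref{fixed eps} without $\mathcal{R}_\eps$.

\medskip
\noindent$\blacktriangleright$ \textbf{Step 2 : Localization.} By Lemma \ref{lem rings}-(ii), the set
$$\Sigma_M:=\big\{(\omega,\vartheta_1,0)\quad\textnormal{s.t.}\quad(\omega,\vartheta_1)\in\Sigma,\quad\mathcal{A}\leqslant M\big\}$$
is compact. For $\omega>0$ the operator $\textnormal{Id}+b^3\omega D\mathcal{K}(0)$ is invertible, so $\vartheta_2=0$ is locally the only solution of the second equation of the limit system. Using Lemma \ref{lem rings}-(i), we can choose a bounded open neighborhood $\mathcal{U}$ of $\Sigma_M$ with two properties:
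\begin{enumerate}[label=\textbullet]
\item the nontrivial solutions of the limit system in $\overline{\mathcal{U}}\cap\{\mathcal{A}\leqslant M\}$ belong to $\Sigma_M$;
\item the trivial points of $\overline{\mathcal{U}}$ satisfy $|\omega-\omega_{\m}|\leqslant\frac12$.
\end{enumerate}
Let $\mathcal{O}:=\mathcal{U}\cap\{\mathcal{A}<M\}$. Let $\mathcal{S}_\eps$ be the intersection of $\overline{\mathcal{O}}$ with the closure of the set of nontrivial solutions of \eqref{fixed eps}.

By the compactness of $\mathcal{K}$, any sequence of points of $\mathcal{S}_\eps$ with $\eps\to0$ has a subsequence converging to a solution of the limit system. If this solution is trivial, the linearized limit system is singular there, since otherwise the implicit function theorem would exclude nontrivial solutions nearby, uniformly in $\eps$. By \eqref{DK} this forces $\omega=\omega_{\m}$. We have shown that
\begin{equation}\label{convergence}
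\sup_{z\in\mathcal{S}_\eps}\operatorname{dist}(z,\Sigma_M)\underset{\eps\to0}{\longrightarrow}0.
\end{equation}

\noindent$\blacktriangleright$ \textbf{Step 3 : The continuum.} At a trivial point of $\overline{\mathcal{O}}$, the linearization of \eqref{fixed eps} acts separately on each Fourier mode. For small $\eps$ it is invertible on the modes other than $\m$. On the mode $\m$ it is equivalent to the linearized equation of V-states for normal displacements proportional to $\cos\m\alpha$. By \cite[Prop. 3.1]{R23}, it is singular exactly when $\Omega$ solves \eqref{Omega annulus}. By \eqref{Omega asymptotics}, the only such point in $\overline{\mathcal{O}}$ is $\omega_*:=\lambda^3\Omega_{\m}^+(\lambda,b)$, and $\omega_*\to\omega_{\m}$.

Multiply $\mathcal{R}_\eps$ by a fixed Lipschitz cut-off function, equal to $1$ near $\overline{\mathcal{O}}$ and supported in a bounded set where $\mathcal{A}\leqslant2M$. For small $\eps$ it becomes a global contraction. Inverting $\textnormal{Id}-\mathcal{R}_\eps(\omega,\cdot)$ turns \eqref{fixed eps} into a fixed point equation for a completely continuous map. By \eqref{DK}, the index of the trivial solution of the limit system is $1$ at a fixed value of $\omega$ slightly below $\omega_{\m}$, and $-1$ at a fixed value slightly above. These indices persist for small $\eps$, so the index changes across $\omega_*$.

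Let $\mathscr{C}_\lambda$ be the connected component of $\mathcal{S}_\eps$ containing $(\omega_*,0,0)$. By Theorem \ref{thm Rabinowitz} it meets $\partial\mathcal{O}$. By \eqref{convergence} it does not meet $\partial\mathcal{U}$ when $\eps$ is small. Hence it contains a point where $\mathcal{A}=M$. Since $\mathscr{C}_\lambda$ is connected and $\mathcal{A}\leqslant M$ on it, the two curves remain embedded and nested. This proves (i) and (ii), and (iii) follows from \eqref{convergence}.

For (iv), take $M$ larger than the bound in Lemma \ref{lem rings}-(iii). On the compact set $\Sigma\cap\{\mathcal{A}=M\}$ we then have $\min\gamma\cdot\nn<0$. By \eqref{convergence}, the same is true for the elements of $\mathscr{C}_\lambda$ with $\mathcal{A}=M$ when $\lambda$ is large. These domains are not star-shaped about the origin. They are not star-shaped about any other point either, because the set of such points is convex and invariant under the rotation of angle $2\pi/\m$.\qed

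\appendix
\section{Formulae on modified Bessel functions}\label{app Bessel}
The following facts can be found in \cite{AS64}. The function $K_0(r)+I_0(r)\log r$ is smooth and even, and for $j\geqslant0$,
\begin{equation}\label{K0 bounds}
\big|(r\partial_r)^jK_0(r)\big|\leqslant C_j\big(1+|\log r|\big)e^{-r/2},\qquad r>0.
\end{equation}
\textbf{Fourier transform :}
\begin{equation}\label{K0 Fourier}
\int_{\R}K_0(|h|)\cos(h\zeta)\,dh=\frac{\pi}{\sqrt{1+\zeta^2}}.
\end{equation}
\textbf{Large argument :} for fixed $n$ and $b\in(0,1)$, as $\lambda\to\infty$,
$$I_n(\lambda)K_n(\lambda)=\frac1{2\lambda}-\frac{4n^2-1}{16\lambda^3}+O(\lambda^{-5}),\qquad I_n(\lambda b)K_n(\lambda)=O\big(e^{-(1-b)\lambda}\big).$$
Consequently, for fixed $\m\geqslant2$ and large $\lambda$, the roots of \eqref{Omega annulus} are real and
\begin{equation}\label{Omega asymptotics}
\lambda^3\Omega_{\m}(\lambda)\to\frac{\m^2-1}4,\qquad\lambda^3\Omega_{\m}^+(\lambda,b)\to\frac{\m^2-1}4,\qquad\lambda^3\Omega_{\m}^-(\lambda,b)\to-\frac{\m^2-1}{4b^3}.
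\end{equation}

\section{Proof of Proposition \ref{prop operator}}\label{app proof}
We work on one component. After a dilation, which replaces $\eps$ by $\eps/\ell$, we may assume that $\ell=1$.

\medskip
\noindent$\blacktriangleright$ \textbf{Step 1 : The linear part.} By \eqref{K0 Fourier}, with $R:=\sqrt{1+\eps^2\zeta^2}$,
$$l(\zeta)=\frac{\zeta^2}{2R(R+1)}-\int_{\R}\big(1-\chi(h)\big)J(|h|)\big(1-\cos h\zeta\big)dh.$$
The first term divided by $\zeta$ is uniformly Lipschitz. The inverse of the first term is $4\zeta^{-2}+2(R^2+R-2)\zeta^{-2}=4\zeta^{-2}+O(\eps^2)$. The integral is $O(e^{-c/\eps}\min(1,\zeta^2))$, and its quotient by $\zeta$ has derivative $O(e^{-c/\eps})$. This proves (i). We also get
\begin{equation}\label{L consistent}
\big\|\mathcal{L}\vartheta-\tfrac14\partial_s\kappa\big\|_{H^{k-4}}\lesssim\eps^2\|\vartheta\|_{H^k}.
\end{equation}

\noindent$\blacktriangleright$ \textbf{Step 2 : The far field.} Write $\mathcal{N}=N+\im(e^{-\ii\theta}\mathbf{w})$. Here $\mathbf{w}(s)$ is the velocity induced by the other components, and by the given component with the weight $1-\chi(s'-s)$. In these integrals $|\gamma(s)-\gamma(s')|\geqslant c$, so the kernel and all its derivatives are exponentially small. Since $\gamma$ is one derivative smoother than $\vartheta$,
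$$\|\mathbf{w}\|_{H^{j+1}}\lesssim e^{-c/\eps}\big(1+\|\vartheta\|_{H^j}\big),\qquad j\leqslant k.$$
The differential of $\mathbf{w}$ with respect to $\vartheta$ is exponentially small as well. Furthermore,
$$\partial_s^{k+1}\im(e^{-\ii\theta}\mathbf{w})=-\re(e^{-\ii\theta}\mathbf{w})\,\partial_s^{k+1}\vartheta+O_{L^2}\big(1+\|\vartheta\|_{H^k}\big).$$
In the integral of (ii), the first term is handled by an integration by parts. It remains to study $N$.

\medskip
\noindent$\blacktriangleright$ \textbf{Step 3 : The cubic structure.} For $|h|\leqslant1$ and $y,y'\in[0,1]$, we call \textit{increments} the functions
$$\delta_{y,y'}\theta:=\theta(s+yh)-\theta(s+y'h),\qquad\delta\theta:=\delta_{1,0}\theta.$$
Their $H^j$ norms are bounded both by $C(1+\|\vartheta\|_{H^j})$ and by $C|h|(1+\|\vartheta\|_{H^{j+1}})$. We have
$$X:=\frac{|\gamma(s+h)-\gamma(s)|^2}{h^2}=\int_0^1\!\!\int_0^1\cos(\delta_{y,y'}\theta)\,dy\,dy'\in[M^{-2},1].$$
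Define $J_1$ by $J(|h|\sqrt X)=J(|h|)+(X-1)J_1(h,X)$. By \eqref{K0 bounds}, the functions $J(|h|)$ and $J_1$, and all their derivatives with respect to $\partial_X$ and $h\partial_h$, are bounded by multiples of
$$\varpi(h):=\eps^{-3}\big(1+\big|\log|h/\eps|\big|\big)e^{-c|h|/\eps}.$$
This weight satisfies
\begin{equation}\label{moments}
\int|h|^p\varpi(h)\,dh\lesssim\eps^{p-2},\qquad p\geqslant0.
\end{equation}
Since $\chi(h)J(|h|)h$ is odd, we may replace $\vartheta$ by $\theta$ in the definition of $\mathcal{L}$. Thus
\begin{equation}\label{N formula}
N=\int\chi(h)\Big[J(|h|)\big(\sin\delta\theta-\delta\theta\big)+(X-1)J_1(h,X)\sin\delta\theta\Big]dh.
\end{equation}
Up to averaging in $(y,y')$, each term in the bracket is a product of three increments and of a smooth function of the increments and of $X$. That function and its derivatives are $O(\varpi)$, and each increment is $O(|h|)$ in $L^\infty$.

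The tame product and composition estimates therefore bound the bracket in $H^j$ by $Ch^2\varpi(1+\|\vartheta\|_{H^j})$. With \eqref{moments}, this gives the first estimate in (ii).

If $\|\vartheta\|_{H^k}\leqslant M$, the bracket is also $O(|h|^3\varpi)$ in the algebra $H^{k-1}$. Its first two differentials with respect to $\vartheta$ have the same structure, with some increments of $\theta$ replaced by increments of the variations, and they obey the same bounds. This proves the assertions of (iii) on the map $\vartheta\mapsto\mathcal{N}$.

Finally, Taylor's formula gives
\begin{equation}\label{Taylor}
\delta_{y,y'}\theta=(y-y')\kappa(s)h+O(h^2),\qquad X=1-\tfrac1{12}\kappa(s)^2h^2+O(|h|^3).
\end{equation}
So the bracket in \eqref{N formula} is $\kappa(s)^3$ times an odd function of $h$, plus $O(h^4\varpi)$ in $H^{k-4}$. Hence $\|N\|_{H^{k-4}}\lesssim\eps^2$. Together with \eqref{L consistent}, this completes the proof of (iii).

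\medskip
\noindent$\blacktriangleright$ \textbf{Step 4 : The top order term.} Let $g:=\partial_s^k\vartheta$ and apply $\partial_s^{k+1}$ to \eqref{N formula}. The terms in which all the derivatives fall on one increment add up to $DN[\partial_sg]$. Any other term contains at least three increments, each differentiated at most $k$ times. We bound the one of highest order in $L^2$ by $C(1+\|\vartheta\|_{H^k})$. The others have order at most $\frac{k+1}2\leqslant k-3$, so they are $O(|h|)$ in $L^\infty$. By \eqref{moments},
$$\big\|\partial_s^{k+1}N-DN[\partial_sg]\big\|_{L^2}\lesssim1+\|\vartheta\|_{H^k}.$$
It remains to prove that $\big|\int g\,DN[\partial_sg]\,ds\big|\lesssim\|g\|_{L^2}^2$. We have
$$DN[\phi]=\int\chi(h)\Big[c\;\delta\phi+\int_0^1\!\!\int_0^1\widetilde c\;\delta_{y,y'}\phi\,dy\,dy'\Big]dh,$$
with the real coefficients
$$c:=J(|h|\sqrt X)\cos\delta\theta-J(|h|),\qquad\widetilde c:=-\partial_X\big[J(|h|\sqrt X)\big]\sin(\delta\theta)\sin(\delta_{y,y'}\theta).$$
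By \eqref{Taylor}, $c=\kappa(s)^2c_0+c_1$ and $\widetilde c=\kappa(s)^2\widetilde c_0+\widetilde c_1$. The leading coefficients are
$$c_0:=-h^2\Big(\tfrac12J(|h|)+\tfrac1{24}|h|J'(|h|)\Big),\qquad\widetilde c_0:=-\tfrac12(y-y')|h|^3J'(|h|),$$
and the remainders satisfy
$$|c_1|+|\partial_sc_1|+|h\partial_hc_1|+|\widetilde c_1|+|\partial_y\widetilde c_1|+|\partial_{y'}\widetilde c_1|\lesssim|h|^3\varpi(h).$$

We first treat the remainders. In the term $c_1\,g(s)\partial_sg(s)$ we integrate by parts in $s$. In the term $c_1\,g(s)\partial_sg(s+h)$ we integrate by parts in $h$. For $\widetilde c_1$ we write $\partial_sg(s+yh)=h^{-1}\partial_y[g(s+yh)]$ and integrate by parts in $y$, and similarly in $y'$. Each resulting term, including the boundary terms, is bounded by
$$C\|g\|_{L^2}^2\int h^2\varpi\,dh\lesssim\|g\|_{L^2}^2.$$

The coefficients $c_0$ and $\widetilde c_0$ are even in $h$. Their contribution is therefore $\int\kappa^2g\,\mathcal{P}g\,ds$, where $\mathcal{P}$ has the symbol $\ii\zeta p_0(\zeta)$ with
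$$p_0(\zeta):=\int\chi(h)\Big[c_0\,(\cos h\zeta-1)+\int_0^1\!\!\int_0^1\widetilde c_0\,(\cos yh\zeta-\cos y'h\zeta)\,dy\,dy'\Big]dh.$$
The function $p_0$ is real, even and bounded, by \eqref{moments}. On the cosines $\zeta\partial_\zeta$ acts as $h\partial_h$, so an integration by parts in $h$ shows that $\zeta p_0'(\zeta)$ is bounded too. Hence $\zeta p_0(\zeta)$ is Lipschitz uniformly in $\eps$, and \eqref{commutator} gives the required bound. This proves (ii).\qed

\section{Rabinowitz's Theorem}
We use the global bifurcation theorem of \cite{Ra71} in the following local form, see also \cite[Sec. II.3]{K12}.
\begin{theo}[Rabinowitz]\label{thm Rabinowitz}
Let $E$ be a real Banach space and let $\mathcal{T}:\R\times E\to E$ be completely continuous, with $\mathcal{T}(\omega,0)=0$ for all $\omega$. Let $\mathcal{S}$ be the closure of the set of solutions of $x=\mathcal{T}(\omega,x)$ with $x\neq0$, and let $\mathcal{O}\subset\R\times E$ be bounded and open. Assume that
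\begin{enumerate}[label=(\roman*)]
\item $(\omega_*,0)\in\mathcal{O}$, and no other point of $\R\times\{0\}$ belongs to $\mathcal{S}\cap\overline{\mathcal{O}}$;
\item the Leray--Schauder index of $\textnormal{Id}-\mathcal{T}(\omega,\cdot)$ at $0$ changes when $\omega$ crosses $\omega_*$.
\end{enumerate}
Then $(\omega_*,0)\in\mathcal{S}$, and its connected component in the compact set $\mathcal{S}\cap\overline{\mathcal{O}}$ meets $\partial\mathcal{O}$.
\end{theo}

\end{document}
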